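\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\Z{\mathbb Z}
\def\Var{{\rm Var}}
\def\Cov{{\rm Cov}}

\title{A Central Limit Theorem for $\psi$-Mixing Processes\\ With No Condition on the Rate of Mixing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ibragimov showed that the partial sums of a square integrable, stationary, $\varphi$-mixing sequence have either bounded variance or variance $n\ell(n)$ with $\ell$ slowly varying. He conjectured that in the second case they are asymptotically normal. This conjecture, and its functional form due to Iosifescu, are proved here for $\psi$-mixing sequences, with no rate of mixing and no additional moments. Either half of the $\psi$-mixing condition suffices, because either half rules out non-linear growth of the variance. An example shows that the conclusion fails under $\varphi$-mixing even when the process is reversible.
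\end{abstract}

\section{Introduction}\label{sect:intro}

Let $\ldots,X_{-1},X_0,X_1,\ldots$ be a strictly stationary sequence with $E(X_0)=0$ and $E(X_0^2)<\infty$, and put $S_n=X_1+\cdots+X_n$ and $\sigma_n^2=E(S_n^2)$. Call the sequence \emph{reversible} if $(X_{-t})$ and $(X_t)$ have the same law. Write $\|\cdot\|_p$ for the norm in $L^p$, $\|\cdot\|$ for $\|\cdot\|_2$, and $\Rightarrow$ for convergence in distribution. Three measures of dependence are used:
$$
\varphi(n)=\sup|P(H'|H)-P(H')|,\qquad
\psi^*(n)=\sup\frac{P(H\cap H')}{P(H)P(H')},\qquad
\psi'(n)=\inf\frac{P(H\cap H')}{P(H)P(H')},
$$
where $H\in\sigma(X_t:t\le0)$ and $H'\in\sigma(X_t:t\ge n)$ have positive probability. The sequence is $\varphi$-mixing if $\varphi(n)\to0$, and $\psi$-mixing if both $\psi^*(n)\to1$ and $\psi'(n)\to1$. Consideration of $H'$ and its complement gives
\be\label{eq:phipsi}
\varphi(n)\le\min\{\psi^*(n)-1,\ 1-\psi'(n)\}.
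\ee
The right side of (\ref{eq:phipsi}) is unchanged when time is reversed. See \cite{B05} for a survey of these conditions.

The asymptotic normality of $S_n/\sigma_n$ is a delicate matter when all that is known about the variance is that
\be\label{eq:slow}
\sigma_n^2=n\ell(n)
\ee
with $\ell$ slowly varying. For additive functionals of an ergodic reversible Markov chain, Kipnis and Varadhan \cite{KV86} proved it when $\ell(n)\to\kappa\in(0,\infty)$. Zhao, Woodroofe and Voln\'y \cite{ZWV10} asked whether (\ref{eq:slow}) is enough. They showed that it yields the martingale approximation of \cite{WW04}, but that the limit can be a normal distribution with the wrong variance.

The oldest form of this question concerns $\varphi$-mixing sequences. For these, either $\sigma_n$ is bounded or (\ref{eq:slow}) holds automatically \cite[Section 18.2]{IL71}, and in the latter case the same martingale approximation is available. Ibragimov conjectured that $S_n/\sigma_n\Rightarrow{\rm Normal}[0,1]$ whenever $\sigma_n\to\infty$ (see \cite{IL71}), and Iosifescu \cite{Io77} conjectured the invariance principle. Ibragimov \cite{I75} proved asymptotic normality when $E|X_0|^{2+\delta}<\infty$ for some $\delta>0$, and also when the maximal correlations between past and future satisfy $\sum_k\rho(2^k)<\infty$. Peligrad \cite{P85} showed that non-linear growth is the only obstacle:
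\be\label{eq:peligrad}
\mbox{if }\ \varphi(n)\to0\ \mbox{ and }\ \liminf_{n\to\infty}\frac{\sigma_n^2}{n}>0,\quad\mbox{then}\quad
\Big(\frac{S_{\lfloor nt\rfloor}}{\sigma_n}\Big)_{0\le t\le1}\Rightarrow\mathbb B,
\ee
where $\mathbb B$ is standard Brownian motion. To my knowledge the conjectures have remained undecided for $\psi$-mixing sequences.

The main result here, Theorem \ref{thm:clt}, proves them for such sequences, and under either half of the definition alone. If $\psi^*(n)\to1$, or if $\psi'(n)\to1$, however slowly, then $\sigma_n^2/n$ has a finite limit. Unless $\sigma_n$ is bounded, this limit is positive and the invariance principle holds. The reason is Proposition \ref{prop:scales}: stationarity and a one-sided bound force the amounts of dependence at the scales $1,2,4,\ldots$ to be summable. In the other direction, Theorem \ref{thm:ex} gives a reversible $\varphi$-mixing sequence which satisfies (\ref{eq:slow}) and has no non-degenerate normal limit under any normalization. Thus the two theorems decide the question under each of $\psi$-mixing, its two halves, and $\varphi$-mixing in one or both directions of time.

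Other partial results on the conjectures are in \cite{P90} and \cite{BP98}. Bradley \cite{B87} showed that Ibragimov's rate is essentially sharp under $\rho$-mixing. For later work on reversible chains, see \cite{LPP12} and \cite{B25}. I also recall an announcement in 2026 of a machine-found counterexample to the original $\varphi$-mixing conjecture, built from bounded causal feedback and rare large values; I have not been able to consult it. Related devices are used in Section \ref{sect:ex}, and no priority is claimed for them or for the failure of the original conjecture. The point of Theorem \ref{thm:ex} is that reversibility does not repair it.

\section{Generalities}\label{sect:gen}

Until Theorem \ref{thm:clt}, let $\xi=(\xi_t)$ be a stationary sequence with values in a Polish space whose coefficients satisfy
\be\label{eq:eta}
\min\{\psi^*(1)-1,\ 1-\psi'(1)\}\le\eta,\qquad 0<\eta\le\tfrac18 .
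\ee
An inequality between measures extends from rectangles to the product $\sigma$-field. So (\ref{eq:eta}) says that the joint law of $(\xi_t)_{t\le0}$ and $(\xi_t)_{t\ge1}$ is at most $1+\eta$ times the product of its marginals (the \emph{upper case}), or at least $1-\eta$ times that product (the \emph{lower case}). Intervals are intervals of integers, and $C$ denotes absolute constants.

Let $A$ and $B$ be finite subsets of $\Z$, one lying entirely to the left of the other. Write $P_A$ for the law of $\xi_A=(\xi_t)_{t\in A}$, and let
$$
D_{A,B}=\sup_H\big|P(\xi_B\in H\,|\,\xi_A)-P_B(H)\big|,\qquad b(A,B)=\max\{\|D_{A,B}\|,\|D_{B,A}\|\}.
$$
Then $D_{A,B}\le\eta$ by (\ref{eq:phipsi}), and $b(A,B)$ increases with each of its arguments, by Jensen's inequality. Put $\Delta=P_{A\cup B}-P_A\times P_B$. Both marginals of $\Delta$ vanish, so its positive and negative parts satisfy
\be\label{eq:hahn}
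\int W\,d\Delta^+=\int W\,d\Delta^-=E(WD_{A,B})
\ee
for every non-negative function $W$ of $\xi_A$. If $f$ is a function of $\xi_A$ and $g$ is a function of $\xi_B$, then the Schwarz inequality for the measure $|\Delta|$ gives
\be\label{eq:cov}
|\Cov(f,g)|\le2\sqrt{E(f^2D_{A,B})\,E(g^2D_{B,A})}\le 2\min\big\{\eta\|f\|\,\|g\|,\ b(A,B)\|f\|_4\|g\|_4\big\}.
\ee
The first bound in the minimum is that of \cite{P83}.

The first proposition concerns blocks whose lengths are comparable to the distance between them. For integers $j,k\ge0$, let
$$
A_k=(-2^{k+j},0],\qquad B_k=(2^k,2^k+2^{k+j}],\qquad b_{k,j}=b(A_k,B_k).
$$

\begin{proposition}\label{prop:scales}
If (\ref{eq:eta}) holds, then $\sum_{k=0}^\infty b_{k,j}\le C(j+1)\eta$ for every $j\ge0$.
\end{proposition}

The plan is to multiply together test functions, one for each of many scales, each of which detects the dependence at its own scale. If the factors were independent their effects would accumulate, and (\ref{eq:eta}) limits the total effect. Enough independence is obtained by averaging over the position of the smaller blocks inside the gap between the larger ones. The result is a multiplicative cascade of the kind studied in \cite{KP76}.

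To define it, fix integers $j\ge0$ and $i\ge1$, and let
$$
M=2^i,\qquad L=70i,\qquad h=j+L+3,\qquad \theta=(3/4)^{L/2},
$$
so that $M^2\theta\le2^{-12}$. Let $\xi'$ be an independent copy of $\xi$. Given measurable functions $U_k$ with $1\le U_k\le2M$, put
$$
V_k=U_k(\xi_{A_k},\xi_{B_k}),\qquad V_k'=U_k(\xi_{A_k},\xi'_{B_k}).
$$
Random variables $G_k$ are now defined so that $G_k$ depends only on the coordinates in the convex hull of $A_k\cup B_k$, an interval of length at most $2^{k+j+2}$. For $k<h$, let $G_k=V_k$. For $k\ge h$, the middle half of the gap, $J_k=(2^{k-2},3\cdot2^{k-2}]$, consists of $2^L$ consecutive cells of length $2^{(k-h)+j+2}$. Place a translate of $G_{k-h}$ in each cell, in the same relative position. Let $\bar G_k$ be the average of these translates, and let
$$
G_k=V_k\bar G_k .
$$
Define $G_k'$ in the same way from the $V_k'$, translating $\xi$ and $\xi'$ together.

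\begin{lemma}\label{lem:cascade}
For $k\ge h$,
$$
\big|\log E(G_k)-\log E(V_k)-\log E(G_{k-h})\big|\le\frac{1}{32}\,b_{k-2,j+3},
$$
and the same is true of the primed variables.
\end{lemma}

\begin{proof}
All the variables are functions of the stationary sequence $\zeta_t=(\xi_t,\xi_t')$, and one argument covers both cases. The distance $D_{A,B}$ for $\zeta$ is at most the sum of those for $\xi$ and $\xi'$. So (\ref{eq:hahn}) and (\ref{eq:cov}) apply to $\zeta$, with $2\eta$ and $2b$ in place of $\eta$ and $b$. In particular, functions of $\zeta$ on disjoint intervals have correlation at most $4\eta\le\frac12$. Averaging two such functions with equal variances multiplies the variance by at most $\frac34$. With $z_k=E(G_k)$ and $Z=\bar G_k-z_{k-h}$, it follows that
$$
\|Z\|\le\theta\|G_{k-h}\|.
$$

Next, $\|G_k\|\le4Mz_k$ for all $k$. This is clear for $k<h$. If it holds for $k-h$, then
\be\label{eq:Z}
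\|Z\|\le4M\theta z_{k-h}\le z_{k-h},
\ee
and so $\|G_k\|\le2M\|\bar G_k\|\le4Mz_{k-h}\le4Mz_k$, the last step because $V_k\ge1$.

Now $z_k-E(V_k)z_{k-h}=E(V_kZ)$, where $Z$ is a centered function of $\zeta_{J_k}$. In this expectation, first make $\zeta_{B_k}$ independent of $\zeta_{A_k\cup J_k}$, and then make $\zeta_{A_k}$ independent of $\zeta_{J_k}$. The expectation becomes zero. By (\ref{eq:hahn}) with $W=|Z|$, the two steps change it by at most $4ME(|Z|D_{A_k\cup J_k,B_k})$ and $4ME(|Z|D_{J_k,A_k})$, where $D$ refers to $\zeta$. Each of these two pairs of sets lies in a pair of intervals of length $2^{k+j+1}$ with $2^{k-2}$ sites between them. So both $D$'s have norm at most $2b_{k-2,j+3}$, and (\ref{eq:Z}) gives
$$
|z_k-E(V_k)z_{k-h}|\le16M\|Z\|\,b_{k-2,j+3}\le64M^2\theta\,b_{k-2,j+3}\,z_{k-h}\le\frac{b_{k-2,j+3}}{64}\,z_{k-h}.
$$
The lemma follows, since $E(V_k)\ge1$ and $|\log(1+x)|\le2|x|$ for $|x|\le\frac12$.
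\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:scales}]
Fix $N$, and let $\Sigma_j=\sum_{k=0}^Nb_{k,j}$. For given $j$, let $D_k$ be whichever of $D_{A_k,B_k}$ and $D_{B_k,A_k}$ has the larger norm, and let $D_k^*$ be its non-increasing rearrangement on $(0,1)$. For given $i$, choose a function $W_k$ of the same block as $D_k$ for which
$$
0\le W_k\le M,\qquad E(W_k)=1,\qquad E(W_kD_k)\ge D_k^*(2^{-i}).
$$
For instance, take $W_k=M$ where $D_k>D_k^*(2^{-i})$, a suitable constant where equality holds, and $0$ elsewhere. Consider a Hahn decomposition of $P_{A_k\cup B_k}-P_{A_k}\times P_{B_k}$. Let $\Gamma_k$ be its positive set in the upper case and its negative set in the lower case, and build the cascade from
$$
U_k=1+W_k{\bf 1}_{\Gamma_k}.
$$
Both $E(V_k)$ and $E(V_k')$ lie in $[1,2]$. So, by (\ref{eq:hahn}),
\be\label{eq:gain}
\pm\log\frac{E(V_k)}{E(V_k')}\ge\frac12E(W_kD_k)\ge\frac12D_k^*(2^{-i}),
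\ee
with the plus sign in the upper case and the minus sign in the lower.

When the recursion is unfolded, $G_k$ is an average of products of translates of $V_k,V_{k-h},\ldots$. In each product the pairs of blocks are nested, so all the left blocks precede all the right blocks. The corresponding product in $G_k'$ is the same non-negative function, evaluated after the left blocks have been made independent of the right blocks. Thus (\ref{eq:eta}) applies to each product, and
\be\label{eq:budget}
\pm\log\frac{E(G_k)}{E(G_k')}\le2\eta .
\ee
Sum the estimates of Lemma \ref{lem:cascade} over a residue class modulo $h$ in $[0,N]$, use (\ref{eq:gain}) and (\ref{eq:budget}), and then add over the classes. The result is
$$
\sum_{k=0}^ND_k^*(2^{-i})\le4\eta(j+70i+3)+\frac18\Sigma_{j+3}.
$$

Splitting $(0,1)$ into dyadic intervals shows that $b_{k,j}=\|D_k\|\le\sum_{i\ge1}2^{-i/2}D_k^*(2^{-i})$. Since $\sum_{i\ge1}2^{-i/2}<4$, it follows that
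$$
\Sigma_j\le C(j+1)\eta+\frac12\Sigma_{j+3}
$$
for every $j$. Also $\Sigma_j\le(N+1)\eta$ for every $j$. So the inequality may be iterated, and $\Sigma_j\le C\eta\sum_{r\ge0}2^{-r}(j+3r+1)$. This bound does not depend on $N$.
\end{proof}

To use Proposition \ref{prop:scales} in (\ref{eq:cov}), fourth moments are needed. The next lemma supplies them for truncated variables. It is a form of Ottaviani's argument, familiar for $\varphi$-mixing sequences; compare \cite{P85}.

\begin{lemma}\label{lem:moment}
Suppose (\ref{eq:eta}). Let $T_l=g(\xi_1)+\cdots+g(\xi_l)$, where $|g|\le2a$, $E[g(\xi_0)]=0$, and $\|T_l\|\le2a$ for all $l\le N$. Then
$$
\|T_N\|_4\le Ca\qquad\mbox{and}\qquad |E(T_N\,|\,\xi_t,\,t\le0)|\le C\sqrt\eta\,a\quad a.s.
$$
The second bound also holds for $E(T_N\,|\,\xi_t,\,t>N)$.
\end{lemma}

\begin{proof}
Let $P_0$ denote conditional probability given $\xi_t$, $t\le0$. By Chebyshev's inequality and (\ref{eq:phipsi}), $P_0(|T_l|>8a)\le\frac1{16}+\eta\le\frac14$ for $l\le N$. The same bound holds from any other starting time. Let $\tau$ be the first $l$ with $|T_l|>16a$. Then
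$$
\tfrac34P_0(\tau\le N)\le P_0(|T_N|>8a)\le\tfrac14 .
$$
Since $|T_\tau|\le18a$, restarting at $\tau$ gives $P_0(\max_{l\le N}|T_l|>18ra)\le3^{-r}$ for $r\ge1$. So the conditional fourth moment of $T_N$ is at most $Ca^4$, and the first assertion follows.

On the future, the measure $|P_0-P|$ has mass at most $2\eta$ and is dominated by $P_0+P$. Since $E(T_N)=0$, the second assertion follows from the Schwarz inequality. The last one is obtained by reversing time.
\end{proof}

\begin{proposition}\label{prop:orth}
There are absolute constants $\eta_0>0$ and $C_0$ with the following property. If (\ref{eq:eta}) holds with $\eta\le\eta_0$, then for every $n\ge1$ and every $f$ with $E[f(\xi_0)^2]<\infty$,
$$
\Big|\Var\Big[\sum_{t=1}^nf(\xi_t)\Big]-n\Var[f(\xi_0)]\Big|\le C_0\sqrt\eta\;n\Var[f(\xi_0)].
$$
\end{proposition}

\begin{proof}
The proof is by induction on $n$, the case $n=1$ being trivial. The constants will satisfy $C_0\sqrt{\eta_0}\le1$ and $\eta_0\le10^{-2}$. All that is used from the induction hypothesis is that $\Var[\sum_{t\le l}g(\xi_t)]\le2l\Var[g(\xi_0)]$ for all $l<n$ and all $g$. Let $X_t=f(\xi_t)$ have mean $0$ and variance $1$. It suffices to bound the sum of $\Cov(X_s,X_t)$ over $1\le s<t\le n$ by $C\sqrt\eta\,n$ in absolute value. The pairs with $t-s=1$ contribute at most $2\eta n$, by (\ref{eq:cov}).

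To any other pair, assign the largest $k$ for which the dyadic intervals $(r2^k,(r+1)2^k]$ containing $s$ and $t$ are neither equal nor adjacent. Their indices $r$ then differ by $2$ or $3$. The pairs assigned to $k$ form at most $2n2^{-k}$ disjoint rectangles $I\times J$, where $I$ and $J$ are intervals of length at most $2^k<n$. On each rectangle, $t-s\le2^{k+2}$ and $b(I,J)\le b_{k,1}$.

Let $\lambda=\eta^{-1/4}$, $a_k=\lambda2^{k/2}$, and $e_k=E(|X_0|{\bf 1}_{\{|X_0|>a_k\}})$. Summing a geometric series gives
\be\label{eq:ek}
\sum_{k\ge0}2^{k/2}e_k\le\frac4\lambda .
\ee
For a rectangle assigned to $k$, write $X_t=X_t'+X_t''$, where $X_t'$ and $X_t''$ are the centered versions of $X_t{\bf 1}_{\{|X_t|\le a_k\}}$ and $X_t{\bf 1}_{\{|X_t|>a_k\}}$. Let $S_I'$ and $S_I''$ denote their sums over $I$. By the induction hypothesis, Lemma \ref{lem:moment} applies to $S_I'$ and $S_J'$ with $a=a_k$. There are three kinds of terms.

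First, $|\Cov(S_I',S_J')|\le Cb_{k,1}a_k^2$ by (\ref{eq:cov}). By Proposition \ref{prop:scales}, these terms contribute at most
$$
Cn\lambda^2\sum_kb_{k,1}\le C\sqrt\eta\,n .
$$

Second, $\|S_I''\|_1\le2^{k+1}e_k$, so Lemma \ref{lem:moment} gives $|\Cov(S_I'',S_J')|\le C\sqrt\eta\,a_k2^ke_k$. The same bound holds for $\Cov(S_I',S_J'')$. By (\ref{eq:ek}), these terms contribute at most
$$
Cn\sqrt\eta\,\lambda\sum_k2^{k/2}e_k\le C\sqrt\eta\,n .
$$

Third, since $a_k\ge\frac12\lambda\sqrt{t-s}$,
$$
|\Cov(X_s'',X_t'')|\le e_k^2+E\big(|X_sX_t|{\bf 1}_{\{\min(|X_s|,|X_t|)>\frac12\lambda\sqrt{t-s}\}}\big).
$$
The terms $e_k^2$ contribute at most $2n\sum_k2^ke_k^2\le32\sqrt\eta\,n$, again by (\ref{eq:ek}). In the other terms, bound the product by the square of its larger factor. By stationarity they contribute at most $nE[X_0^2(N^++N^-)]$, where
$$
N^{\pm}=\#\{t\ge1:|X_{\pm t}|>\tfrac12\lambda\sqrt t\}.
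$$
Now $E(N^+)\le4/\lambda^2=4\sqrt\eta$. So, given the process up to any time $s\ge0$, the probability that some $t>s$ is counted in $N^+$ is at most $q=4\sqrt\eta+\eta\le\frac12$. Hence $P(N^+\ge r\,|\,\xi_0)\le q^r$ and $E(N^+|\,\xi_0)\le2q$. The same is true of $N^-$, by reversing time. Therefore $E[X_0^2(N^++N^-)]\le20\sqrt\eta$.

None of the constants $C$ depends on $C_0$ or $\eta_0$. So $C_0$ may be chosen first and $\eta_0$ afterwards, and the induction is complete.
\end{proof}

Now return to the sequence $(X_t)$ of Section \ref{sect:intro}.

\begin{theorem}\label{thm:clt}
Let $(X_t)$ be strictly stationary, with $E(X_0)=0$ and $E(X_0^2)<\infty$. Suppose that $\psi^*(n)\to1$ or that $\psi'(n)\to1$. Then
$$
\kappa=\lim_{n\to\infty}\frac{\sigma_n^2}{n}
$$
exists and is finite, and $\kappa=0$ only if $\sup_n\sigma_n<\infty$. If $\sigma_n$ is unbounded, then
$$
\Big(\frac{S_{\lfloor nt\rfloor}}{\sigma_n}\Big)_{0\le t\le1}\Rightarrow\mathbb B .
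$$
With probability one, the conditional distributions given $X_t$, $t\le0$, have the same limit.
\end{theorem}

\begin{proof}
Given $0<\epsilon<1$, choose $\eta\le\eta_0$ with $C_0\sqrt\eta\le\epsilon$. Then choose $m$ with $\min\{\psi^*(m)-1,1-\psi'(m)\}\le\eta$. For $N\ge m$, divide $\Z$ into blocks whose lengths are alternately $N$ and $m$. The vectors formed by the $X_t$ in the long blocks are a stationary sequence satisfying (\ref{eq:eta}), and so are those formed in the short blocks. By Proposition \ref{prop:orth}, the sum over $r$ successive long blocks has norm between $(1-\epsilon)\sqrt r\sigma_N$ and $(1+\epsilon)\sqrt r\sigma_N$. The sum over $r$ successive short blocks has norm at most $2\sqrt r\sigma_m$. So
\be\label{eq:sandwich}
\frac{(1-\epsilon)\sigma_N-2\sigma_m}{\sqrt{N+m}}\le\liminf_{n\to\infty}\frac{\sigma_n}{\sqrt n}\le\limsup_{n\to\infty}\frac{\sigma_n}{\sqrt n}\le\frac{(1+\epsilon)\sigma_N+2\sigma_m}{\sqrt{N+m}} .
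\ee
In particular the limit superior is finite. Let $N\to\infty$ along a sequence on which $\sigma_N/\sqrt N$ tends to its limit inferior, and then let $\epsilon\to0$. This shows that $\kappa$ exists. If $\sigma_N$ is unbounded, then the left side of (\ref{eq:sandwich}) is positive for some $N$, so $\kappa>0$. The invariance principle now follows from (\ref{eq:phipsi}) and (\ref{eq:peligrad}).

For the last assertion, note that deleting the first $m$ summands does not affect the limit, conditional or not. After they are deleted, the conditional law of the path is almost surely within $\varphi(m)$ of its unconditional law in total variation. Let $m\to\infty$.
\end{proof}

\begin{corollary}\label{cor:doeblin}
Let $(X_t)$ be stationary, centered, square integrable, and mixing in the sense of ergodic theory. If $\psi'(n)>0$ for some $n$, or $\psi^*(n)<\infty$ for some $n$, then the conclusions of Theorem \ref{thm:clt} hold.
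\end{corollary}

\begin{proof}
Bradley \cite{B83} showed that, for a stationary mixing sequence, these conditions imply $\psi'(n)\to1$ and $\psi^*(n)\to1$, respectively.
\end{proof}

\begin{remark}
For a Markov chain, $\psi'(n)>0$ is Doeblin's minorization condition, and it implies an exponential rate of mixing. Corollary \ref{cor:doeblin} shows that the resulting central limit theorem survives when the Markov property is dropped, although the rate is lost.
\end{remark}

\begin{remark}
Proposition \ref{prop:scales} plays the part of Ibragimov's condition $\sum_k\rho(2^k)<\infty$. It is consistent with arbitrarily slow mixing because $b_{k,j}$ measures dependence at one scale only, whereas $\rho(2^k)$ also registers the dependence at all larger scales.
\end{remark}

\section{Examples}\label{sect:ex}

For a stationary sequence with finitely many values, write $P(w)$ for the probability of a finite word $w$, $|w|$ for its length, and $uw$ for a concatenation.

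\begin{example}
Let $(\omega_t)$ be such a sequence, and suppose that it is mixing and that $P(uw)\le cP(u)P(w)$ for some $c$ and all words. This includes the equilibrium state, on a full shift, of any continuous potential with Bowen's bounded distortion property \cite{Bo74,W05}; summable variations are not required. If $X_t=f(\omega_t,\ldots,\omega_{t+r})$ is centered, then $\psi^*(r+1)\le c$. By Corollary \ref{cor:doeblin}, either $\sigma_n$ is bounded or the invariance principle holds with normalization $\sqrt{\kappa n}$.
\end{example}

The rest of the section constructs the reversible example. The following fact reduces the verification of $\varphi$-mixing to a single estimate.

\begin{lemma}\label{lem:half}
A strictly stationary sequence with $\varphi(1)<\frac12$ is $\varphi$-mixing.
\end{lemma}

\begin{proof}
Up to null sets, an invariant event $H$ belongs to both the past and the future. If $0<P(H)\le\frac12$, then $\varphi(1)\ge\frac12$. So the sequence is ergodic. By a theorem of Berbee \cite{Be79}, the coefficients of absolute regularity of an ergodic stationary sequence satisfy $\beta(n)\to1-1/r$ for some $r\in\{1,2,\ldots,\infty\}$. Here $\beta(n)\le\varphi(1)<\frac12$, so $\beta(n)\to0$ and the sequence is mixing. By a theorem of Bradley \cite{B80}, a stationary mixing sequence has either $\varphi(n)\to0$ or $\varphi(n)=1$ for all $n$. Both theorems are also stated in \cite[Section 4]{B05}.
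\end{proof}

Let ${\cal C}$ be the class of real stationary sequences $X=(X_t)$ with finitely many values and the following three properties.
\begin{enumerate}
\item[(i)] $X$ is reversible, and $-X$ has the same law as $X$.
\item[(ii)] The covariances are absolutely summable, and $v(X)=\sum_{t\in\Z}E(X_0X_t)>0$.
\item[(iii)] Given that a word $u$ ends at time $0$, where $P(u)>0$, the law of $(X_1,X_2,\ldots)$ has a density $r_u$ with respect to its unconditional law. These densities are uniformly bounded and form a relatively compact subset of $L^2$, and $\chi(X)=\sup_uE(r_u^2)<2$.
\end{enumerate}
For $X\in{\cal C}$,
\be\label{eq:phichi}
\varphi(1)\le\tfrac12\sup_u\|r_u-1\|_1\le\tfrac12\sqrt{\chi(X)-1}<\tfrac12 .
\ee
So $X$ is $\varphi$-mixing, and $S_n/\sqrt n\Rightarrow{\rm Normal}[0,v(X)]$ by (\ref{eq:peligrad}).

Property (iii) passes from a sequence to any coordinatewise function of it, with no increase in $\chi$. Indeed, the new densities come from the old ones by averaging over pasts and taking a conditional expectation. Both operations preserve relative compactness and bounds in $L^2$ and $L^\infty$. In particular, adding an independent i.i.d.\ sequence of symmetric, finite-valued variables preserves ${\cal C}$ and does not increase $\chi$.

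A second operation reduces the variance. Let $X\in{\cal C}$, $0<\delta\le\frac12$, and $0<p<1$. For a word $w$, let $Y(w)$ be the sum of its letters, and put
$$
s(w)=\sin[\gamma Y(w)],\qquad\gamma=\sqrt{p/v(X)} .
$$
Cut each edge of $\Z$ independently with probability $p$. Given the cuts, fill the pieces with words of the proper lengths, so that consecutive pieces receive $w_1,\ldots,w_r$ with probability
\be\label{eq:chain}
\prod_{i=1}^rP(w_i)\prod_{i=1}^{r-1}\big[1-\delta s(w_i)s(w_{i+1})\big].
\ee
These distributions are consistent, because $\sum_{|w|=l}P(w)s(w)=0$ for each $l$, by (i). Let $\tilde X$ be the resulting stationary sequence.

Two sequences are compared through the Wasserstein distance
$$
d_n(X,\tilde X)=\inf\Big\|\sum_{t=1}^n|X_t-\tilde X_t|\Big\|,
$$
where the infimum is over couplings. In the next lemma the variance changes to first order in $\delta$, while $\chi$ changes only to second order. The proof is deferred to the end of the section.

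\begin{lemma}\label{lem:step}
Suppose that $(1+21\delta^2)\chi(X)<2$. Then for all sufficiently small $p$,
$$
\tilde X\in{\cal C},\qquad v(\tilde X)\le(1-\tfrac14\delta)\,v(X),\qquad\chi(\tilde X)\le(1+21\delta^2)\,\chi(X).
$$
Moreover, $d_n(X,\tilde X)\to0$ as $p\to0$, for each $n$.
\end{lemma}

\begin{theorem}\label{thm:ex}
For every $\epsilon>0$ there is a strictly stationary, reversible, $\varphi$-mixing sequence with mean zero, finite variance, and $\varphi(1)\le\epsilon$, for which (\ref{eq:slow}) holds with $\ell$ slowly varying and
$$
\frac{S_{n_j}}{\sigma_{n_j}}\Rightarrow N_1-N_2
$$
along a subsequence. Here $N_1$ and $N_2$ are independent Poisson variables with mean $\frac12$. In particular, no centering and scaling of $S_n$ produces a non-degenerate normal limit.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:ex}]
Assume that $\epsilon<\frac12$. Let $\delta_k=c/k$, where $0<c\le\frac12$ is so small that $\prod_k(1+21\delta_k^2)\le1+4\epsilon^2$. The $k$th application of Lemma \ref{lem:step} below uses $\delta_k$. All the sequences constructed then belong to ${\cal C}$ and have $\varphi(1)\le\epsilon$, by (\ref{eq:phichi}).

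Let $X^{(0)}$ consist of independent fair signs, and let $n_0=1$. Given $X^{(j-1)}$ and $n_{j-1}$, put $v_j=4^{-j-1}/n_{j-1}^2$. Since $\sum_k\delta_k=\infty$, finitely many further applications of Lemma \ref{lem:step} produce a sequence $X^*$ with $v(X^*)\le v_j/j^2$. By taking the values of $p$ small enough, arrange also that $d_{n_{j-1}}(X^{(j-1)},X^*)\le2^{-j-1}$. Choose $n_j>n_{j-1}$ so large that
$$
a_j:=\sqrt{n_jv_j}\ge j\qquad\mbox{and}\qquad\|X_1^*+\cdots+X_{n_j}^*\|\le\frac{2a_j}{j}.
$$
Let the $Z_t^{(j)}$ be i.i.d.\ and independent of $X^*$, equal to $a_j$ and $-a_j$ with probability $1/(2n_j)$ each, and zero otherwise. Put $X^{(j)}=X^*+Z^{(j)}$. Since $Z_t^{(j)}$ has variance $v_j$,
$$
d_{n_{j-1}}(X^{(j-1)},X^{(j)})\le2^{-j-1}+n_{j-1}\sqrt{v_j}=2^{-j}.
$$

The distances $d_n$ increase with $n$. So the $X^{(j)}$ converge in every $d_n$ to a sequence $X$, and $d_{n_j}(X^{(j)},X)\le2^{-j}$. The limit is stationary, reversible, symmetric, and square integrable. The bound $\varphi(1)\le\epsilon$ is equivalent to $|E(fg)-E(f)E(g)|\le\epsilon E(f)$ for all continuous $[0,1]$-valued functions $f$ and $g$ of finitely many past and future coordinates, respectively. It therefore passes to the limit, and $X$ is $\varphi$-mixing by Lemma \ref{lem:half}.

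In a suitable coupling, $S_{n_j}/a_j$ is within $2^{-j}+2/j$ in $L^2$ of $(Z_1^{(j)}+\cdots+Z_{n_j}^{(j)})/a_j$. The latter has variance $1$ and converges in distribution to $N_1-N_2$. Hence $\sigma_{n_j}\sim a_j\to\infty$, and $S_{n_j}/\sigma_{n_j}\Rightarrow N_1-N_2$. Since $\sigma_n$ is unbounded and $X$ is $\varphi$-mixing, (\ref{eq:slow}) holds. The last assertion follows from the convergence of types theorem.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
Write $v=v(X)$ and $K=\|X_0\|_\infty$. Property (i) is clear from (\ref{eq:chain}). Given that there is no cut between $1$ and $n$, the vector $(\tilde X_1,\ldots,\tilde X_n)$ has the law of $(X_1,\ldots,X_n)$. Both sequences are bounded by $K$, so $d_n(X,\tilde X)\to0$.

\emph{The variance.} Expand the second product in (\ref{eq:chain}). For two sites with $r$ cuts between them, only the term containing all $r$ factors $\delta$ contributes to the conditional covariance. So $|E(\tilde X_0\tilde X_t)|\le K^2(1-p+p\delta)^{|t|}$, which is summable.

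Let $\pi(w)=p(1-p)^{|w|-1}P(w)$, a probability distribution on non-empty words. The piece containing the origin has length $l$, with the origin in a specified position, with probability $p^2(1-p)^{l-1}$. The same expansion therefore gives
$$
v(\tilde X)=p\Big[\pi(Y^2)+2\sum_{r\ge1}(-\delta)^r\pi(Ys)^2\pi(s^2)^{r-1}\Big]
=p\,\pi(Y^2)-\frac{2\delta v\,\pi(\gamma Y\sin\gamma Y)^2}{1+\delta\pi(s^2)} .
$$
As $p\to0$, $p\,\pi(Y^2)\to v$. By the central limit theorem for $X$, the law of $\gamma Y$ under $\pi$ converges to that of a normal variable $\Lambda$ whose variance is standard exponential. Thus $E(e^{it\Lambda})=(1+t^2/2)^{-1}$ and $E(\Lambda\sin\Lambda)=4/9$. Second moments are bounded, so $\pi(\gamma Y\sin\gamma Y)\to4/9$. Since
$$
\frac14<\frac{64}{243}\le\frac{2(4/9)^2}{1+\delta\pi(s^2)}\le\frac{32}{81},
$$
it follows that $0<v(\tilde X)\le(1-\delta/4)v$ for small $p$.

\emph{The densities.} It suffices to treat the enlarged sequence which also records, at time $t$, whether the edge $\{t-1,t\}$ is cut. It also suffices to condition on the entire past of that sequence. Write the word in the piece containing $0$ as $uw$, where $u$ ends at $0$ and $w$ may be empty, and let $w'$ be the next word. The past determines $u$, and it determines $\alpha=\delta s(w'')$, where $w''$ is the preceding word. Put
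$$
\pi_0(w)=p(1-p)^{|w|}P(w),\qquad r_u(w)=\frac{P(uw)}{P(u)P(w)},\qquad s_u(w)=s(uw).
$$
By (\ref{eq:chain}), the conditional law of $(w,w')$ given the past is
$$
\pi_0(w)\,r_u(w)\,\frac{1-\alpha s_u(w)}{1-\alpha\,\pi_0(r_us_u)}\;\pi(w')\big[1-\delta s_u(w)s(w')\big].
$$
The unconditional law is $\pi_0(w)\pi(w')[1-\delta\hat s(w)s(w')]$, where $\hat s(w)=E[s(uw)\,|\,w]$. Given $(w,w')$, the rest of the future is independent of the past. So the conditional density of the whole future is
\be\label{eq:R}
R=r_u(w)\,\frac{1-\alpha s_u(w)}{1-\alpha\,\pi_0(r_us_u)}\cdot\frac{1-\delta s_u(w)s(w')}{1-\delta\hat s(w)s(w')} .
\ee
These densities are at most $9\sup_u\|r_u\|_\infty$. Being uniformly bounded functions of the countably valued variable $(w,w')$, they form a relatively compact subset of $L^2$.

\emph{The bound on $\chi$.} Given $w$, the last factor in (\ref{eq:R}) has mean $1$ and variance at most $4\delta^2/(1-\delta)\le8\delta^2$ under the unconditional law. Hence
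\be\label{eq:R2}
E(R^2)\le(1+8\delta^2)\,\frac{(1+\alpha^2)\,\pi_0(r_u^2)-2\alpha\,\pi_0(r_u^2s_u)}{[1-\alpha\,\pi_0(r_us_u)]^2}.
\ee
The terms of first order in $\alpha$ cancel in the limit, because
\be\label{eq:indep}
\sup_u\big|\pi_0(r_u^is_u)-\pi_0(r_u^i)\,\pi_0(s_u)\big|\to0\qquad\mbox{as }p\to0,\quad\mbox{for }i=1,2.
\ee

To verify (\ref{eq:indep}), note that under $\pi_0$ the word $w$ is $(X_1,\ldots,X_T)$, where $T$ is an independent geometric variable which tends to infinity in probability. For fixed $T$, $r_u(w)=E(r_u\,|\,X_1,\ldots,X_T)$. By compactness, $E(r_u\,|\,X_1,\ldots,X_n)\to r_u$ in $L^2$, uniformly in $u$. So $r_u(w)^i$ may be replaced by the uniformly bounded variable $f_u=E(r_u\,|\,X_1,\ldots,X_n)^i$. The error in $L^1$ is uniformly small when $n$ is large and $p$ is small. For $n'>n$, the variable $s_u(w)$ may be replaced by
$$
g_u=\sin\Big[\gamma Y(u)+\gamma\sum_{n'<t\le T}X_t\Big],
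$$
with an error of at most $\gamma n'K$. Finally, $|\Cov(f_u,g_u)|\le2\varphi(n'-n)\|f_u\|_\infty$, where $\varphi$ refers to $X$. Letting $p\to0$, then $n'\to\infty$, and then $n\to\infty$ proves (\ref{eq:indep}).

Now $\pi_0(r_u)=1$ and $\pi_0(r_u^2)\le\chi(X)$. So, with $\bar s=\pi_0(s_u)$, the fraction in (\ref{eq:R2}) is at most
$$
\chi(X)\Big[1+\frac{\alpha^2(1-\bar s^2)}{(1-\alpha\bar s)^2}\Big]+o(1)\le(1+4\delta^2)\,\chi(X)+o(1),
$$
uniformly over pasts. Since $(1+8\delta^2)(1+4\delta^2)\le1+20\delta^2$, the lemma follows.
\end{proof}

\begin{remark}
The two theorems differ in how the scales add up. Links of strength $\delta_k$ at widely separated scales are compatible with $\varphi$-mixing when $\sum\delta_k^2$ is small, and they remove the variance per term when $\sum\delta_k=\infty$. By Proposition \ref{prop:scales}, a bound on $\psi^*$ or $\psi'$ requires the strengths themselves to be summable. The sequence of Theorem \ref{thm:ex} has $\psi^*(n)=\infty$ and $\psi'(n)=0$ for all $n$, by Corollary \ref{cor:doeblin}. It is not a Markov chain, since a $\varphi$-mixing chain mixes exponentially fast.
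\end{remark}

\begin{thebibliography}{99}

\bibitem{Be79} Berbee, H. C. P. (1979). \emph{Random Walks with Stationary Increments and Renewal Theory}. Mathematisch Centrum, Amsterdam.

\bibitem{BP98} Berkes, I. and Philipp, W. (1998). Limit theorems for mixing sequences without rate assumptions. \emph{Ann. Probab.} {\bf 26}, 805--831.

\bibitem{Bo74} Bowen, R. (1974). Some systems with unique equilibrium states. \emph{Math. Systems Theory} {\bf 8}, 193--202.

\bibitem{B80} Bradley, R. C. (1980). On the $\varphi$-mixing condition for stationary random sequences. \emph{Duke Math. J.} {\bf 47}, 421--433.

\bibitem{B83} Bradley, R. C. (1983). On the $\psi$-mixing condition for stationary random sequences. \emph{Trans. Amer. Math. Soc.} {\bf 276}, 55--66.

\bibitem{B87} Bradley, R. C. (1987). The central limit question under $\rho$-mixing. \emph{Rocky Mountain J. Math.} {\bf 17}, 95--114.

\bibitem{B05} Bradley, R. C. (2005). Basic properties of strong mixing conditions. A survey and some open questions. \emph{Probab. Surveys} {\bf 2}, 107--144.

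\bibitem{B25} Bradley, R. C. (2025). On the central limit question for strictly stationary, reversible Markov chains. arXiv:2508.12951.

\bibitem{I75} Ibragimov, I. A. (1975). A note on the central limit theorem for dependent random variables. \emph{Theory Probab. Appl.} {\bf 20}, 135--141.

\bibitem{IL71} Ibragimov, I. A. and Linnik, Yu. V. (1971). \emph{Independent and Stationary Sequences of Random Variables}. Wolters-Noordhoff, Groningen.

\bibitem{Io77} Iosifescu, M. (1977). Limit theorems for $\varphi$-mixing sequences. A survey. In \emph{Proc. Fifth Conf. on Probability Theory (Bra\c sov, 1974)}, 51--57.

\bibitem{KP76} Kahane, J.-P. and Peyri\`ere, J. (1976). Sur certaines martingales de Benoit Mandelbrot. \emph{Adv. Math.} {\bf 22}, 131--145.

\bibitem{KV86} Kipnis, C. and Varadhan, S. R. S. (1986). Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions. \emph{Comm. Math. Phys.} {\bf 104}, 1--19.

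\bibitem{LPP12} Longla, M., Peligrad, C. and Peligrad, M. (2012). On the functional central limit theorem for reversible Markov chains with nonlinear growth of the variance. \emph{J. Appl. Probab.} {\bf 49}, 1091--1105.

\bibitem{P83} Peligrad, M. (1983). A note on two measures of dependence and mixing sequences. \emph{Adv. Appl. Probab.} {\bf 15}, 461--464.

\bibitem{P85} Peligrad, M. (1985). An invariance principle for $\varphi$-mixing sequences. \emph{Ann. Probab.} {\bf 13}, 1304--1313.

\bibitem{P90} Peligrad, M. (1990). On Ibragimov--Iosifescu conjecture for $\varphi$-mixing sequences. \emph{Stochastic Process. Appl.} {\bf 35}, 293--308.

\bibitem{W05} Walters, P. (2005). Regularity conditions and Bernoulli properties of equilibrium states and $g$-measures. \emph{J. London Math. Soc.} {\bf 71}, 379--396.

\bibitem{WW04} Wu, W. B. and Woodroofe, M. (2004). Martingale approximations for sums of stationary processes. \emph{Ann. Probab.} {\bf 32}, 1674--1690.

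\bibitem{ZWV10} Zhao, O., Woodroofe, M. and Voln\'y, D. (2010). A central limit theorem for reversible processes with nonlinear growth of variance. \emph{J. Appl. Probab.} {\bf 47}, 1195--1202. arXiv:1005.4124.

\end{thebibliography}

\end{document}
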